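\documentclass{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\begin{document}

\title{Epimorphisms of knot groups can increase the crossing number exponentially}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
It has been asked whether an epimorphism from the group of a knot $K$ onto the group of a knot $K'$ forces the crossing number of $K$ to be at least that of $K'$. We show that it does not, even for hyperbolic knots. There is a constant $C$ such that, for every $n$, the group of a hyperbolic knot with at most $Cn$ crossings and at most $C$ bridges maps onto the group of a hyperbolic knot with at least $2^n$ bridges, and hence at least $2^n$ crossings.
\end{abstract}

\maketitle

\section{Introduction}

All manifolds and embeddings are smooth. For a knot $K$ in ${\mathbb S}^3$ let $G(K)$ be the fundamental group of its exterior. The {\it crossing number} $c(K)$ is the least number of crossings in a diagram of $K$, and the {\it bridge number} $b(K)$ is the least number of local maxima. We write $K\geq K'$ when there is an epimorphism $G(K)\to G(K')$. In several respects $K'$ is then no more complicated than $K$. Its Alexander polynomial divides that of $K$, and Agol and Liu \cite{AL} proved Simon's conjecture that $G(K)$ maps onto only finitely many knot groups. The work of Kitano and Suzuki \cite{KS} on this order led to the following question; see \cite{Suzuki}.
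\[
\mbox{Does $K\geq K'$ imply $c(K)\geq c(K')$?}
\]
A positive answer would give another proof of Simon's conjecture. The inequality holds for the relations found among prime knots with up to eleven crossings \cite{KS} \cite{HKMS}. For 2-bridge knots, Boileau, Boyer, Reid and Wang proved the first assertion below and Suzuki proved the second.

\vskip 3mm
\noindent{\bf Theorem 1.1 \cite{BBRW} \cite{Suzuki}.} {\it Let $K$ be a 2-bridge knot and $K'$ a nontrivial knot. Suppose that there is an epimorphism $G(K)\to G(K')$ with nontrivial kernel. Then $K'$ is a 2-bridge knot, and $c(K)\geq 3c(K')$.}

\vskip 3mm

\noindent
We answer the question in the negative. No polynomial in $c(K)$ bounds $c(K')$, and no function of $b(K)$ bounds $b(K')$.

\vskip 3mm
\noindent{\bf Theorem 1.2.} {\it There is a constant $C$ such that for every $n\geq1$ there are hyperbolic knots $K_n\geq K_n'$ with
\[
c(K_n)\leq Cn,\qquad b(K_n)\leq C,\qquad c(K_n')\geq b(K_n')\geq 2^n.
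\]}

\vskip 3mm

The knots $K'_n$ are made as follows. Let $O$ be a trivial knot with meridian $\ell$ and preferred longitude $\eta$, and let $V$ be its exterior. By a {\it filling} we mean one of the following manifolds $Q$, glued to $V$ along $\partial V$.

\vskip 1mm
(a) A trefoil exterior with meridian $\eta$ and preferred longitude $\ell$.

(b) A solid torus in which $\ell\eta^N$ bounds a disk, where $N\geq1$.
\vskip 1mm

\noindent
In both cases $V\cup Q$ is a 3-sphere, so a knot $k\subset V$ becomes a knot $k(Q)$. The strands of $k$ that pass through $O$ are tied into parallel trefoils in case (a), and receive $N$ full twists in case (b). We construct a sequence of knots $k_n\subset V$ with the following two properties.

\vskip 3mm
\noindent{\bf Proposition 1.3.} {\it (1) For every $n\geq1$ and every filling $Q$ we have $b(k_n(Q))\geq 2^n$.

(2) There is a constant $N_0$ such that, for every $n\geq1$, the knot $k_n(Q)$ is hyperbolic for some filling $Q$ of type {\rm (b)} with $N\leq N_0$.}

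\vskip 3mm
\noindent{\bf Proposition 1.4.} {\it For every filling $Q$ there is a constant $C_Q$ such that, for every $n\geq1$, some hyperbolic knot $K\geq k_n(Q)$ satisfies $c(K)\leq C_Qn$ and $b(K)\leq C_Q$.}

\vskip 3mm

Theorem 1.2 follows at once, because only $N_0$ fillings are needed and a nontrivial knot has $c\geq b$. The filling (a) gives a second family of examples, in which $K_n'$ is a satellite of the trefoil.

The construction resembles Taniyama's proof \cite{Taniyama} that the diagrams of a nontrivial knot have unbounded unknotting numbers. He ties doubled strands into parallel trefoils. The doubled strands leave the knot unchanged, while the trefoils produce an essential torus that rules out every cheap simplification. Similar effects appear here on the two sides of an epimorphism. In the target, knotting or twisting parallel strands produces a surface that rules out every position with few bridges. In the source, doubled strands carry the relations of the group and disturb nothing that passes under them.

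The saving comes from sending a meridian of $K$ to $\eta$, the loop around the whole bunch of strands. One strand of the source then does the work of exponentially many strands of the target. Accordingly, our theorem does not answer the restricted question for epimorphisms that preserve meridians. That question remains open. It contains the conjecture $c(K_1\#K_2)\geq c(K_1)$; see \cite[Conjecture 4]{Malyutin}.

Several ingredients come from earlier work. Gonz\'alez-Acu\~na \cite{GA} and Johnson \cite{Johnson} showed that a finitely generated group with one normal generator is a quotient of a knot group, and Lemma 3.1 is Johnson's construction with a count of crossings. Normal generators other than meridians are studied in \cite{SWW}, and Cha and Suzuki \cite{CS} used them to find pairs $K\geq K'$ with no meridian-preserving epimorphism. Hass, Snoeyink and Thurston \cite{HST} used powers of a braid to make small unknots whose spanning disks are exponentially complicated. Lemma 2.1 is the classical argument with Whitehead graphs and waves, and the sweep-out in the proof of Proposition 1.3 (1) follows the representativity arguments of Ozawa \cite{Ozawa} and Pardon \cite{Pardon}.

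Section 2 contains the construction of $k_n$ and the proof of Proposition 1.3. Section 3 contains the proof of Proposition 1.4, followed by a corollary and two questions.

\section{Proof of Proposition 1.3}

Write ${\mathbb S}^3={\mathbb R}^3\cup\{\infty\}$ and $S=\{z=0\}\cup\{\infty\}$. Let $P_i=(i,0,0)$ for $1\leq i\leq6$, with indices read modulo 6. We take $O$ to be the simple closed curve in the $xz$-plane made of six vertical segments through $P_1,\dots,P_6$, joined above $S$ in the pairs $(1,2),(3,4),(5,6)$ and below $S$ in the pairs $(2,3),(4,5),(6,1)$. The six-holed sphere $\Sigma=S\cap V$ cuts $V$ into an upper handlebody $H_+$ and a lower handlebody $H_-$, each of genus three.

The circle formed by the $x$-axis and $\infty$ meets $\Sigma$ in six arcs $e_1,\dots,e_6$, where $e_i$ lies between $P_i$ and $P_{i+1}$. These arcs cut $\Sigma$ into two disks $R$ and $R'$. The $xz$-plane, together with $\infty$, contains meridian disks $D_i$ with $D_i\cap\Sigma=e_i$. The disks $D_1,D_3,D_5$ cut $H_+$ into a ball, and $D_2,D_4,D_6$ cut $H_-$ into a ball.

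By a {\it curve} we mean a simple closed curve in $\Sigma$ that neither bounds a disk in $\Sigma$ nor is parallel into $\partial\Sigma$. Its {\it word} is the cyclic list of its crossings with the arcs $e_i$, each recorded with its direction. The word is reduced exactly when the curve forms no bigon with these arcs. Let $|u|$ be the length of the reduced word of $u$.

Let $\iota$ denote the geometric intersection number and $T_a$ the Dehn twist along $a$. For curves $a,u,v$ and $m\geq1$ we have \cite[Proposition 3.4]{FM}
\begin{equation}\label{twist}
\iota(T_a^m(u),v)\geq m\,\iota(a,u)\,\iota(a,v)-\iota(u,v).
\end{equation}
Let $v$ be the curve surrounding $e_i$ and the two holes at its ends. Then $\iota(\,\cdot\,,v)=2\iota(\,\cdot\,,e_i)$, and summing over $i$ gives
\begin{equation}\label{length}
|T_a^m(u)|\geq m\,\iota(a,u)\,|a|-|u|.
\end{equation}

We now fix a curve $\alpha$. Mark fourteen points in order along the arcs, with
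\[
1,2\in e_1,\quad 3,4\in e_2,\quad 5,6,7\in e_3,\quad 8,9\in e_4,\quad 10,11\in e_5,\quad 12,13,14\in e_6.
\]
Join them by disjoint arcs as follows.
\begin{align*}
\mbox{In $R$:}\quad&(1,8),\ (2,7),\ (3,6),\ (4,5),\ (9,14),\ (10,13),\ (11,12).\\
\mbox{In $R'$:}\quad&(1,14),\ (2,3),\ (4,13),\ (5,12),\ (6,11),\ (7,8),\ (9,10).
\end{align*}
The result is a single curve $\alpha$, which visits the points in the order
\[
1,\ 8,\ 7,\ 2,\ 3,\ 6,\ 11,\ 12,\ 5,\ 4,\ 13,\ 10,\ 9,\ 14.
\]
Its word is reduced, so $|\alpha|=14$. Adding 7 to each label modulo 14 preserves both lists and takes $e_i$ to $e_{i+3}$. Thus $\alpha$ has the same position with respect to the even arcs as with respect to the odd arcs. A {\it block} is the square of a cyclic permutation of the word of $\alpha$ or of its inverse.

We need two lemmas.

\vskip 3mm
\noindent{\bf Lemma 2.1.} {\it Suppose that the reduced word of a curve $k$ contains $s$ disjoint blocks. Then the boundary of every essential disk in $H_+$ or $H_-$ meets $k$ in at least $s$ points.}

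\vskip 3mm

\noindent{\bf Proof.} By the symmetry of $\alpha$ it is enough to treat $H_+$. Put $k$ in the position given by its reduced word, and set $D=D_1\cup D_3\cup D_5$. Then $k$ and $\partial D$ form no bigon on $\partial H_+$. Indeed, each of the three annuli of $\partial H_+-\Sigma$ has a core that misses $k$ and crosses $\partial D$ exactly once. A bigon cannot meet such a core, and a bigon missing the cores would shorten the word of $k$.

Cutting $\partial H_+$ along $\partial D$ gives a sphere with six holes. For $i=1,3,5$, call the two holes coming from $D_i$ by the names $i$ and $i'$, where $i$ faces $R$ along $e_i$ and $i'$ faces $R'$. The curve $\alpha$ is cut into seven arcs, which join the pairs
\[
\{1,3'\},\ \{3,1\},\ \{1',3\},\ \{3',5'\},\ \{5,3'\},\ \{3,5\},\ \{5',1'\}.
\]
These pairs are the edges of a graph $\Theta$ consisting of three paths from $3$ to $3'$: one through $1$, one through $5$, and one through $1'$ and $5'$. So $\Theta$ is connected, and it stays connected when any one vertex is deleted. Each of the seven arcs is read from a subword of length at most four, and every block contains this subword or its inverse. Hence, for each edge of $\Theta$, at least $s$ distinct arcs of $k$ join the corresponding holes.

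Let $E$ be an essential disk in $H_+$. If $\partial E$ and $\partial D$ form a bigon, push $\partial E$ across an innermost one. No arc of $k$ in this bigon has both ends on $\partial D$, so the number of points of $\partial E\cap k$ does not increase. We may therefore assume that there is no such bigon. We may also remove all circles of $E\cap D$.

If $E$ misses $D$, then $\partial E$ separates the six holes into two nonempty sets. Otherwise an outermost arc of $E\cap D$ in $E$ cuts off a subarc of $\partial E$ with both ends on one hole and with interior disjoint from $\partial D$. As there is no bigon, this subarc separates the other five holes into two nonempty sets. In either case some edge of $\Theta$ joins the two sets, and $\partial E$ crosses the $s$ corresponding arcs of $k$. $\Box$

\vskip 3mm

Let $\gamma_0$ be a round circle in $S$ surrounding $P_1,P_2,P_3$. Choose a mapping class $\psi$, fixing each $P_i$, such that $\gamma=\psi(\gamma_0)$ and $\alpha$ fill $\Sigma$. A high power of a pseudo-Anosov class will do. Since they fill, there is a constant $\kappa$ such that every curve $u$ satisfies
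\[
0<|u|\leq\kappa\,(\iota(u,\alpha)+\iota(u,\gamma)).
\]
Fix an even integer $m\geq 8\kappa+8$, and define
\[
\tau=T_\alpha^mT_\gamma^m,\qquad k_n=\tau^n(\gamma).
\]

\vskip 3mm
\noindent{\bf Lemma 2.2.} {\it Let $n\geq1$, and let $u$ be a curve with $\iota(u,k_n)=0$, for example $k_n$ itself. Then the boundary of every essential disk in $H_+$ or $H_-$ meets $u$ in at least $4^n$ points.}

\vskip 3mm

\noindent{\bf Proof.} Let $(a,a')$ be $(\alpha,\gamma)$ or $(\gamma,\alpha)$. If a curve $v$ satisfies $\iota(v,a')\leq\iota(v,a)$, then (\ref{twist}) gives
\begin{equation}\label{pingpong}
\iota(T_a^m(v),a')\geq(m-1)\,\iota(v,a)\geq 2\,\iota(v,a)=2\,\iota(T_a^m(v),a).
\end{equation}
Put $u_0=\tau^{-n}(u)$. Then $0=\iota(u_0,\gamma)<\iota(u_0,\alpha)$, and $T_\gamma$ fixes $u_0$. So $u=T_\alpha^m(v)$, where $v=(T_\gamma^mT_\alpha^m)^{n-1}(u_0)$. Set $A=\iota(v,\alpha)$. Applying (\ref{pingpong}) $2n-2$ times gives $A\geq4^{n-1}$ and $\iota(v,\gamma)\leq A$. In particular $|v|\leq2\kappa A$.

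Put $v$, $\alpha$ and the arcs $e_i$ pairwise in minimal position. A word for $u$ is obtained from the word of $v$ by inserting $m$ turns around $\alpha$ at each of the $A$ points of $v\cap\alpha$. This word has length $14mA+|v|$ and contains $mA/2$ disjoint blocks. By (\ref{length}), reducing it deletes at most $2|v|\leq4\kappa A$ letters. Each deleted letter damages at most one block. Hence at least $mA/2-4\kappa A\geq4A\geq4^n$ blocks survive, and Lemma 2.1 applies. $\Box$

\vskip 3mm

\noindent{\bf Proof of Proposition 1.3.} (1) Put $k=k_n(Q)$ and $b=b(k)$. Choose a height function $h$ on the 3-sphere $V\cup Q$ whose restriction to $k$ is Morse with $2b$ critical points. Take a product neighborhood $\Sigma\times[-1,1]$ of $\Sigma$ in $V$. Make it so thin that $h$ also has $2b$ nondegenerate critical points on each of the curves $k_\pm=k\times\{\pm1\}$. Set
\[
X=Q\cup(\Sigma\times[-1,1]).
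\]
The closure of the complement of $X$ consists of copies of $H_+$ and $H_-$, in which $k_+$ and $k_-$ correspond to $k_n$.

We claim that $\partial X$ is incompressible in $X$. The two pieces of $X$ meet in the six annuli ${\mathcal A}=\partial\Sigma\times[-1,1]$. These are $\pi_1$-injective in both pieces, since $\ell$ has infinite order in $\pi_1(Q)$. Suppose that there is a compressing disk, and choose one meeting $\mathcal A$ in as few components as possible. The usual cutting and pasting shows that each component is an arc spanning one of the annuli.

An outermost such arc would cut off a disk in one piece whose boundary crosses the cores of $\mathcal A$ exactly once. This is impossible, because the union of the six cores is null-homologous modulo 2 on the boundary of either piece. So the disk misses $\mathcal A$. Its boundary then lies in $\Sigma\times\{\pm1\}$ or in an annulus of $\partial Q-{\mathcal A}$. These surfaces are also $\pi_1$-injective in their pieces, which is a contradiction. The claim follows.

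Smooth the corners of $X$, and perturb $h$ so that it is Morse on $\partial X$ with distinct critical values. Since $\partial X$ has positive genus, some level sphere, transverse to $\partial X$ and to $k_\pm$, meets $\partial X$ in a circle that is essential on $\partial X$. Among these essential circles choose one, $\delta$, that is innermost on the level sphere. It bounds a disk whose interior meets $\partial X$ only in inessential circles. Removing these by cutting and pasting gives a compressing disk for $\partial X$ with boundary $\delta$.

By the claim, this disk lies in one of the two handlebodies. By Lemma 2.2, $\delta$ meets $k_+$ or $k_-$ in at least $4^n$ points. A level sphere meets each of these curves in at most $2b$ points. Therefore $b\geq4^n/2\geq2^n$.

\vskip 2mm

(2) We first show that the exterior $M$ of the link $k_n\cup O$ is hyperbolic. The surface $F=\Sigma\cap M$ consists of two four-holed spheres. It cuts $M$ into two handlebodies, which we again call $H_\pm$. The rest of $\partial H_\pm$ consists of four pairwise nonparallel annuli, one along $k_n$ and three along $O$.

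A homotopically nontrivial simple loop in $F$ is either a meridian of $O$ or a curve to which Lemma 2.2 applies. In the first case it represents a primitive class in $H_1(H_\pm)$. In the second it meets every essential disk of $H_\pm$. Thus $F$ is incompressible, and $M$ is irreducible.

Let $A$ be an incompressible annulus in $H_\pm$ with boundary in $F$. We claim that $A$ is parallel into $\partial H_\pm$. If it is not, a boundary compression of $A$ gives an essential disk disjoint from $A$. Both components of $\partial A$ are then meridians of $O$. They are homologous up to sign, so they belong to the same bridge of $O$ and cobound an annulus $A'$ in $\partial H_\pm$. The torus $A\cup A'$ lies in a handlebody and carries a primitive homology class. It therefore bounds a solid torus in which $A'$ is longitudinal. So $A$ is parallel to $A'$, and the claim follows.

Now let $T$ be an incompressible torus in $M$, isotoped to meet $F$ minimally. It does not lie in a handlebody, so $F$ cuts it into incompressible annuli. Each of these is parallel to an annulus in $\partial H_\pm$. By minimality that annulus is not contained in $F$, so it contains exactly one of the four annuli of $\partial H_\pm\cap\partial M$. It follows that $T$ is parallel to a component of $\partial M$.

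Suppose that $M$ is Seifert fibered. The components of $F$ are incompressible and have negative Euler characteristic, so $F$ can be made horizontal. Then $H_+$ is a product between the two components of $F$, and each annulus of $\partial H_+\cap\partial M$ joins these two components. But $\tau$ and $\psi$ fix each $P_i$, so $P_1$ and $P_2$ lie on the same side of $k_n$. The annulus along the bridge from $P_1$ to $P_2$ thus has both ends on the same component, a contradiction.

By Thurston's hyperbolization theorem \cite{Thurston}, $M$ is hyperbolic. By the $2\pi$-theorem \cite{BH} and hyperbolization, there is a universal bound on the number of slopes on one cusp of a two-cusped hyperbolic 3-manifold whose Dehn fillings are not hyperbolic. Any integer $N_0$ larger than this bound has the required property. $\Box$

\section{Proof of Proposition 1.4}

We begin with a length on free groups that is measured by braids. Diagrams are drawn in the $xz$-plane and viewed from the side $y<0$, which we call the front. Let $F_r$ be the fundamental group of a horizontal plane punctured at $(1,0),\dots,(r,0)$, with base point $(r+1,0)$. Its generator $t_i$ passes in front of the other punctures, circles the $i$-th one, and returns the same way. The sense of rotation is chosen so that $t_it_{i+1}\cdots t_j$ surrounds the punctures $i,\dots,j$.

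For $w\in F_r$ let $\beta(w)$ be the $(r+1)$-braid whose first $r$ strands are vertical and whose last strand traces $w$. Let $\|w\|$ be the least number of crossings in a braid diagram of $\beta(w)$. Then
\begin{equation}\label{norm}
\|w^{-1}\|=\|w\|,\qquad\|ww'\|\leq\|w\|+\|w'\|,\qquad\|t_i\|\leq2r.
\end{equation}
The first $r$ strands may cross each other in such a diagram. For this reason $\|w\|$ can be much smaller than the word length of $w$.

\vskip 3mm
\noindent{\bf Lemma 3.1.} {\it Let $\rho:F_r\to G$ be an epimorphism. Suppose that for each $i<r$ there are $w_i\in F_r$ and $\varepsilon_i=\pm1$ with
\[
\rho(t_i)^{\varepsilon_i}=\rho(w_it_rw_i^{-1}).
\]
Then some knot $K_0$ admits an epimorphism $G(K_0)\to G$ and has a diagram with at most $2\sum_i\|w_i\|+O(r^2)$ crossings and $O(r)$ local maxima.}

\vskip 3mm

\noindent{\bf Proof.} Let $U$ be the closure of the trivial $r$-braid, with the closing arcs on the left. Its group is $F_r$. Put $\varepsilon_r=1$, and orient the $i$-th component so that its positive meridian is $t_i^{\varepsilon_i}$.

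For each $i<r$ we attach a band inside a horizontal slab of its own. The core of the band leaves the $r$-th strand for position $r+1$. It then descends along the last strand of $\beta(w_i^{\pm1})$, and finally passes in front of the other strands to the $i$-th strand. The sign is chosen so that carrying the meridian $t_r$ along the core turns it into $w_it_rw_i^{-1}$. Draw each of these braids with $\|w_i\|$ crossings, and draw the band flat, adding a half twist if the orientations require it.

The bands join the components of $U$ into a knot $K_0$. In the $i$-th slab each crossing of the braid gives at most two crossings of $K_0$, and the two ends of the band give $O(r)$ more. Each band adds a bounded number of local maxima. This proves the stated bounds.

Label each arc of $U$ by the image under $\rho$ of its Wirtinger generator. Give both edges of a band the same label. This label starts as $\rho(t_r)$, and is conjugated according to the Wirtinger rule whenever the band passes under $U$. The two edges run in opposite directions. So a strand that passes under the band is conjugated by an element and then by its inverse, and emerges with its original label. At a half twist all labels are equal. The $i$-th band ends with the label $\rho(w_it_rw_i^{-1})=\rho(t_i)^{\varepsilon_i}$, which is the label of the strand that it joins.

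The labels therefore satisfy all Wirtinger relations of $K_0$, and define a homomorphism $G(K_0)\to G$. Its image contains every $\rho(t_i)$. $\Box$

\vskip 3mm

The next lemma makes the source hyperbolic. A statement of this kind without the bounds is proved in \cite{SW}.

\vskip 3mm
\noindent{\bf Lemma 3.2.} {\it For each $b$ there is a constant $C_b$ with the following property. If $K_0$ has a diagram with $q$ crossings and at most $b$ local maxima, then there is a hyperbolic knot $K\geq K_0$ with $c(K)\leq q+C_b$ and $b(K)\leq C_b$.}

\vskip 3mm

\noindent{\bf Proof.} We may assume that $b\geq2$ and that there are exactly $b$ maxima. Pull each maximum in front of the other strands to the right side of the diagram, and then to the top. Treat the minima in the same way, pulling them to the bottom. This presents $K_0$ as two standard trivial $b$-string tangles joined by a $2b$-braid with $q+O(b^2)$ crossings.

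Call a compact orientable 3-manifold with nonempty boundary {\it excellent} if it is not a ball, is irreducible and boundary-irreducible, and contains no essential annulus or torus. We use two known results.

\vskip 1mm
(i) (Kawauchi \cite[Theorem 1.1]{Kawauchi}, applied to a trivial tangle.) For $b\geq2$ there is a $b$-string tangle in the ball, joining the same pairs of endpoints as the trivial one, whose exterior is excellent. This exterior admits a map to the exterior of the trivial tangle that is a homeomorphism on the boundary and the identity on the $2b$-holed boundary sphere.

(ii) (Myers \cite[Lemma 2.1]{Myers}.) Let two excellent manifolds be glued along a connected subsurface of their boundaries with negative Euler characteristic. If this subsurface and its complement in the boundary are incompressible in both manifolds, then the union is excellent.
\vskip 1mm

Replace each of the two trivial tangles by a fixed tangle as in (i), and call the resulting knot $K$. This adds numbers of crossings and maxima that depend only on $b$. By (ii) the exterior of $K$ is excellent, so $K$ is hyperbolic \cite{Thurston}. The two maps in (i), with the identity on the braid, give a proper map of degree one from the exterior of $K$ to the exterior of $K_0$. Such a map is surjective on fundamental groups. $\Box$

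\vskip 3mm

\noindent{\bf Proof of Proposition 1.4.} Fix $Q$, and put $G=G(k_n(Q))$. Implied constants below may depend on $Q$, but not on $n$.

\vskip 2mm

Step 1. A small diagram of the link $k_n\cup O$.

The mapping class $\tau^n\psi$ is induced by a pure 6-braid with $O(n)$ crossings. Hence there is a diffeomorphism of ${\mathbb S}^3$, supported near $S$, that preserves horizontal planes, commutes with the reflection in $S$, and restricts to $(\tau^n\psi)^{-1}$ on $S$. It carries $k_n\cup O$ to a link whose diagram has the following parts, from top to bottom:

\vskip 1mm
three caps;

a pure 6-braid $B$ with $q=O(n)$ crossings;

a round ring $k_n$ around the first three strands;

the reflection of $B$ in $S$;

three cups.
\vskip 1mm

\noindent
The two braids contribute opposite writhes. So the parallel of $O$ in the plane of the diagram is the preferred longitude $\eta$. The three strands inside the ring run in alternating directions, so the linking number of $k_n$ and $O$ is $\pm1$.

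Let $\Lambda$ be the group of this link, based on a vertical line to the right of the diagram. Let $\mu$ be the Wirtinger generator of the front half of the ring. The Wirtinger relations show that $\Lambda$ is generated by $\mu$ and the six meridians of $O$ just above the ring.

\vskip 2mm

Step 2. A formula for $\eta$.

Cut the parallel of $O$ at the tops and bottoms of the two braids, which gives 24 arcs. Join each cut point to the base line by a horizontal path in front of the link. Each arc then determines an element of $\Lambda$. Listing the arcs in order along $O$, we have
\[
\eta=f_1f_2\cdots f_{24}.
\]
We base $\ell$ at the same starting point as $\eta$. The arcs along the caps and cups give the identity, and so do the three arcs that pass outside the ring. The three arcs through the ring give elements $\mu^{\pm1}$, with exponent sum $\varepsilon=\pm1$. The twelve arcs through the braids give elements that we call $u_1,\dots,u_{12}$, in order. Moving the powers of $\mu$ to the right, we obtain
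\begin{equation}\label{eta}
\eta=v_1\cdots v_{12}\,\mu^{\varepsilon},\qquad v_j=\mu^{d_j}u_j\mu^{-d_j},\qquad|d_j|\leq3.
\end{equation}

Consider the braid through which the arc of $u_j$ passes. The fundamental group of its complement is $F_6$, which we identify with the group of the punctured plane at the end next to the ring. Let $p_{j1},\dots,p_{j6}\in\Lambda$ be the images of its six generators. Then $u_j=U_j(p_{j1},\dots,p_{j6})$ for an element $U_j\in F_6$. We claim that
\begin{equation}\label{longitude}
\|U_j\|=O(n).
\end{equation}

To see this, add the arc and its two horizontal paths to the braid as a seventh strand. This gives a 7-braid with at most $2q+O(1)$ crossings. At the end away from the ring, attach the inverse of the original braid together with a vertical seventh strand. The first six strands now form a trivial braid. When they are straightened, the seventh strand traces $U_j$ or its inverse. Hence $\|U_j\|\leq3q+O(1)$, which proves (\ref{longitude}).

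Carrying the meridian $\ell$ along the parallel of $O$ also shows that
\begin{equation}\label{conjugate}
p_{ji}=g_{ji}^{-1}\ell^{\pm1}g_{ji},
\end{equation}
where $g_{ji}$ is an initial segment of the product $f_1\cdots f_{24}$.

\vskip 2mm

Step 3. Generating $G$ by conjugates of $\eta$.

The group $G$ is generated by the images of $\Lambda$ and $\pi_1(Q)$. We use the same names for elements and their images, and put $x=\eta$. For the filling (a) we have
\[
\pi_1(Q)=\langle x,y\mid xyx=yxy\rangle,\qquad\ell^{\pm1}=(xy)^3x^{-6}.
\]
For the filling (b) we put $y=x$, and we have $\ell=x^{-N}$. In both cases $x$ and $y$ generate $\pi_1(Q)$, we have $y=(xy)x(xy)^{-1}$, and $\ell$ is a word of a fixed length $s$ in $x^{\pm1}$ and $y^{\pm1}$.

Put $h_{ji}=\mu^{d_j}g_{ji}^{-1}$. By (\ref{conjugate}), the element
\[
\mu^{d_j}p_{ji}\mu^{-d_j}=h_{ji}\ell^{\pm1}h_{ji}^{-1}
\]
is a product of $s$ factors of the form $h_{ji}x^{\pm1}h_{ji}^{-1}$ or $h_{ji}y^{\pm1}h_{ji}^{-1}$. List all these factors, ordered first by $j$, then by $i$, and then by their position in the product. Append $y$ and $x$ to the list. It has $r=72s+2$ entries, a number independent of $n$. Define $\rho:F_r\to G$ by sending $t_1,\dots,t_r$ to these entries in order.

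Let $\theta_j:F_6\to F_r$ send the $i$-th generator to the product of the $s$ consecutive generators that belong to the pair $(j,i)$. Then
\[
\rho(\theta_j(U_j))=v_j.
\]
A diagram of $\beta(\theta_j(U_j))$ is obtained from one of $\beta(U_j)$ as follows. Replace each of the first six strands by $s$ parallel strands, and add the remaining vertical strands on the two sides. The last strand passes in front of those added on the right, once at each end. Therefore
\[
\|\theta_j(U_j)\|\leq s^2\|U_j\|+2r=O(n).
\]

Call an element of $G$ {\it short} if it equals $\rho(w)$ for some $w$ with $\|w\|=O(n)$. By (\ref{norm}), a product of boundedly many short elements and their inverses is short. We have just seen that each $v_j$ is short, and so are $x$ and $y$. By (\ref{eta}), $\mu$ is short. Hence every $u_j$ is short, and then so are all $f_i$, $g_{ji}$ and $h_{ji}$.

In particular the image of $\rho$ contains $x$, $y$, $\mu$ and, by (\ref{conjugate}), all $p_{ji}$. So $\rho$ is onto. Moreover, each $\rho(t_i)$ is conjugate to $x^{\pm1}=\rho(t_r)^{\pm1}$ by a short element, namely by $1$, by $xy$, or by an element $h$ or $hxy$ with $h$ one of the $h_{ji}$.

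Lemma 3.1 now gives a knot $K_0\geq k_n(Q)$ that has a diagram with $O(n)$ crossings and $O(1)$ local maxima. Lemma 3.2, applied to this diagram, gives the required knot $K$. $\Box$

\vskip 3mm

The braid index, the arc index and the stick number of a nontrivial knot are each at least its bridge number. Each is also at most a linear function of its crossing number \cite{Yamada} \cite{BP} \cite{Negami}. So Theorem 1.2 has the following consequence.

\vskip 3mm
\noindent{\bf Corollary 3.3.} {\it Let $I$ be the crossing number, the bridge number, the braid index, the arc index or the stick number. The hyperbolic knots $K_n\geq K_n'$ satisfy $I(K_n)=O(n)$ and $I(K_n')\geq2^n$. In particular none of these invariants is monotone under epimorphisms of knot groups.}

\vskip 3mm
\noindent{\bf Question 3.4.} {\it Suppose that an epimorphism $G(K)\to G(K')$ takes a meridian to a meridian. Must $c(K)\geq c(K')$ hold?}

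\vskip 3mm
\noindent{\bf Question 3.5.} {\it Is there a constant $a$ such that $K\geq K'$ implies $c(K')\leq a^{c(K)}$?}

\vskip 3mm
\noindent{\bf Remark 3.6.} (1) By \cite{AL}, $c(K')$ is bounded by some function of $c(K)$ whenever $K\geq K'$. Theorem 1.2 shows that any such function grows at least exponentially.

(2) The group $G(K_n')$ is generated by a bounded number of conjugates of one element, although $b(K_n')$ tends to infinity. The meridional rank conjecture asserts that this cannot happen when the element is a meridian.

(3) The constants in the proof are large, and we have not tried to reduce them. It would be of interest to find the least $b$ for which the group of a $b$-bridge knot maps onto the group of a knot with more than $b$ bridges. Theorem 1.1 shows that $b\geq3$.

\end{document}
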